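\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Annihilating the higher homotopy of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

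\begin{abstract}
We show that every complex algebraic variety $X$ admits an alteration $Y \to X$, with $Y$ smooth, which factors up to homotopy through the classifying space of $\pi_1(Y)$. Thus a single alteration induces zero on all higher homotopy groups, and turns every cohomology class of $X$, with arbitrary local coefficients, into a class of the fundamental group. We deduce that the rational cohomology ring of any projective manifold embeds in that of a projective group.
\end{abstract}

\maketitle

\section{Introduction}

How much of the topology of a complex variety $X$ survives on its proper covers? For cohomology with finite coefficients, nothing does: by a theorem of Bhatt \cite[Theorem 1.1]{Bhatt}, each class of positive degree dies on some finite cover. This is false with rational coefficients, since alterations of projective manifolds are injective on rational cohomology. The case $X = \P^1$ suggests what to ask instead. The fundamental class survives on a cover of genus two, but there it comes from the fundamental group, and so it dies on the universal covering space. Our main result says that the entire homotopy type of every variety behaves in this way.

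\begin{theorem}
\label{main}
Let $X$ be a complex variety. There is an alteration $f:Y \to X$, with $Y$ smooth and quasi-projective, such that $f$ is homotopic to a composite
\[ Y \longrightarrow B\pi_1(Y) \longrightarrow X, \]
where the first map classifies the universal cover. In particular, $\pi_n(Y) \to \pi_n(X)$ is zero for all $n \geq 2$, and the map from the universal cover of $Y$ to $X$ is null-homotopic.
\end{theorem}

\begin{corollary}
\label{maincor}
Let $f:Y \to X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item For every local system $A$ on $X$, the map $f^*:H^*(X,A) \to H^*(Y,f^*A)$ factors through the group cohomology $H^*(\pi_1(Y),f^*A)$.
\item If $X$ is smooth and projective, then $Y$ is projective and the ring $H^*(X,\Q)$ embeds in $H^*(\pi_1(Y),\Q)$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} is a counterpart of Bhatt's theorem with no finiteness condition on the coefficients. It is also a proper counterpart of Artin's theorem that a smooth variety is Zariski locally aspherical \cite{Artin}. In topology, aspherical spaces mapping onto a given space are supplied by Kan--Thurston \cite{KT} and by hyperbolization \cite{Gromov,DJ}, but those constructions are not algebraic. In algebraic geometry the obvious source of group cohomology is maps to curves and abelian varieties. This cannot suffice: the Hodge structure of a very general surface of degree at least $5$ in $\P^3$ lies outside the tensor category generated by abelian varieties \cite[\S 7]{Deligne}. We know of no earlier proof of Corollary \ref{maincor} even for such a surface.

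A stronger question, usually attributed to Gromov, is whether every projective variety is dominated by an aspherical projective manifold. We do not settle it: we do not show that $Y$ itself is aspherical. We also do not know whether $f$ can be taken finite.

\subsubsection*{An informal outline of the proof}
We first replace $X$ by a tower of families of stable pointed rational curves and finite covers, in the style of de Jong \cite{dJ}. Loops around the boundary of the tower are then recorded faithfully by products of Dehn twists on several punctured spheres. As in the work of Bogomolov--Katzarkov \cite{BK}, we wish to kill high powers of these twists. A theorem of Dahmani yields an aspherical space if one kills powers of \emph{individual} twists. The difficulty is that the boundary loops only give products of twists whose exponents satisfy certain linear relations. To overcome it, we map all the spheres to a single sphere by rational functions, chosen so that the twist about each vanishing cycle downstairs lifts to a product satisfying those relations. This is a condition on the valuations of the functions, and it must hold for all valuations of the function field at once. We find a piecewise linear solution by folding every edge of every dual tree over a half-line, and then show that it comes from rational functions. This construction is the main new ingredient.

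\subsubsection*{Notation and conventions}
Varieties are integral, separated and of finite type over $\C$, and carry the analytic topology. An alteration is a proper, surjective, generically finite morphism. For a finite set $P$ with at least three elements, $M_P \subset \Mbar_P$ are the moduli spaces of smooth and of stable $P$-pointed curves of genus $0$, and $\Mod(P) = \pi_1(M_P)$ is the pure mapping class group. A \emph{curve} on the $P$-punctured sphere is an isotopy class of simple closed curves with at least two punctures on each side. The resulting partition of $P$ is its \emph{type}. Types are preserved by $\Mod(P)$, and distinct disjoint curves have different types. A \emph{multicurve} is a possibly empty set of disjoint curves. We write $\delta_c$ for the Dehn twist about $c$. A product of powers of twists about disjoint curves is a \emph{multitwist}; it determines the curves that occur and their exponents (see \cite[Chapter 3]{FM}).

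\subsubsection*{Organisation of the paper}
In \S\ref{sec:dahmani} we use Dahmani's theorem to construct aspherical spaces. In \S\ref{sec:towers} we study towers of stable curves, and in \S\ref{sec:folding} we construct the rational functions. Theorem \ref{main} is proved in \S\ref{sec:proof}. The application to group cohomology, and an example showing that algebraicity is needed, are in \S\ref{sec:application}.

\section{A theorem of Dahmani}
\label{sec:dahmani}

This section produces the aspherical space through which our alteration will factor. We start with a standard lemma, from which all our continuous maps will be obtained.

\begin{lemma}
\label{obstruction}
Let $\phi:G \to G'$ be a homomorphism of groups, $W$ a $G$-CW complex, and $W'$ a $G'$-space. Suppose that the fixed set of $\phi(A)$ in $W'$ is weakly contractible for each isotropy group $A$ of $W$. Then there is a $\phi$-equivariant map $W \to W'$, unique up to equivariant homotopy.
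\end{lemma}
\begin{proof}
An equivariant map on a cell $G/A \times D^n$ is a map from $D^n$ to the fixed set of $\phi(A)$. So maps and homotopies extend cell by cell.
\end{proof}

Fix a finite set $T$ with at least five elements and an integer $N \geq 1$. For a curve $c$ on the $T$-punctured sphere put $t_c = \delta_c^N$. For a set $\calS$ of curves, let $H(\calS) \subset \Mod(T)$ be generated by the $t_c$ with $c \in \calS$. We call $\calS$ \emph{closed} if it is preserved by $H(\calS)$.

\begin{theorem}[Dahmani; Dahmani--Hagen--Sisto]
\label{dahmani}
There is an integer $N_0 \geq 1$, depending only on $|T|$, such that the following hold whenever $N_0$ divides $N$, the set $\calS$ is closed, and $H = H(\calS)$.
\begin{enumerate}
\item $H$ is presented by the generators $t_c$, $c \in \calS$, and the relations $t_c t_{c'} t_c^{-1} = t_{t_c(c')}$. (For disjoint curves these are commutation relations.)
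\item For some subset $\calS_0 \subset \calS$, the group $H$ is presented by the generators $t_c$, $c \in \calS_0$, and relators of the form $[t_c, w t_{c'} w^{-1}]$, where $c$ and $w(c')$ are distinct and disjoint.
\item The stabiliser in $H$ of $c \in \calS$ is generated by the $t_{c'}$ with $c' \in \calS$ equal to or disjoint from $c$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are \cite[Theorem 2.2]{Dahmani}; see also \cite[Theorem 3.1]{DHS}. Part (3) is the description of stabilisers in \cite[\S 4]{DHS}, which follows from \cite[Corollary 3.6]{DHS}. These results are stated for any composite rotating family whose rotations are large compared with the projection constant. Curves, with annular projections and the groups $\langle t_c \rangle$, form such a family \cite[\S 5]{DHS}. The axioms \cite[Definitions 1.1 and 1.3]{DHS} pass, with the same constants, to the action of $H$ on the invariant subset $\calS$.

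Assume from now on that $N_0$ divides $N$. For a multicurve $\mu \subset \calS$, let $A_\mu$ be the free abelian group generated by the $t_c$ with $c \in \mu$. Let $G \subset \Mod(T)$ be a subgroup which preserves $\calS$ and contains $H(\calS)$. An \emph{$\calS$-model for $G$} is a $G$-CW complex $E$ whose isotropy groups all have the form $A_\mu$, and in which the fixed set of every $A_\mu$ is contractible. One constructs a model by attaching cells $G/A_\mu \times D^n$ to kill the homotopy groups of the fixed sets. It is unique up to $G$-homotopy equivalence by Lemma \ref{obstruction}. Since $A_\mu \cap A_\nu = A_{\mu \cap \nu}$, every subgroup of an $A_\mu$ also has contractible fixed set in $E$.

\begin{proposition}
\label{aspherical}
If $E$ is an $\calS$-model for $G$, then $E/G$ is aspherical.
\end{proposition}
\begin{proof}
The group $H = H(\calS)$ is normal in $G$, and $G/H$ acts freely on the cells of $E/H$. So it suffices to show that $E/H$ is contractible, and we may take $G = H$. We use induction on the number of types occurring in $\calS$, the case $\calS = \emptyset$ being clear. The inductive step is a pushout construction of the kind used in \cite{LW}.

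Choose a type occurring in $\calS$. Let $\calS' \subset \calS$ consist of the curves of all other types, and put $H' = H(\calS')$, a normal subgroup of $H$. Comparing the abelianisations of the two presentations in Theorem \ref{dahmani} shows that $\calS_0$ is a set of representatives for $\calS/H$. Hence $H'$ is normally generated by the $t_c$ with $c \in \calS_0 \cap \calS'$. Each relator in the second presentation involves two different types, so it disappears when these generators are killed. Thus $H/H'$ is free on the $t_c$ with $c \in \calS_1 := \calS_0 \setminus \calS'$.

For $c \in \calS_1$, let $\calS_c \subset \calS'$ be the closed set of curves in $\calS$ which are distinct and disjoint from $c$. By Theorem \ref{dahmani}(3), the stabiliser of $c$ is $C_c = \langle t_c \rangle \times H(\calS_c)$; the product is direct because $t_c$ has infinite order modulo $H'$. Let $E'$ be an $\calS'$-model for $H$, and $E_c$ an $\calS_c$-model for $H(\calS_c)$. Let $t_c$ act trivially on $E_c$, and let $C_c$ act on $\R$ by translations through its factor $\langle t_c \rangle$. Lemma \ref{obstruction} gives a $C_c$-map $\R \times E_c \to E'$. Define $E$ to be the double mapping cylinder of
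\[ E' \longleftarrow \coprod_{c \in \calS_1} H \times_{C_c} (\R \times E_c) \longrightarrow \coprod_{c \in \calS_1} H \times_{C_c} E_c. \]
Its isotropy groups have the required form. If $\mu \subset \calS'$, the right hand map is a homotopy equivalence on $A_\mu$-fixed sets, so $E^{A_\mu} \simeq (E')^{A_\mu}$ is contractible. Otherwise $\mu$ contains exactly one curve outside $\calS'$. After translating by $H$, this is some $c \in \calS_1$, and then $E^{A_\mu} = (E_c)^{A_{\mu \setminus \{c\}}}$ is contractible. So $E$ is an $\calS$-model.

By induction, $E'/H'$ and all the $E_c/H(\calS_c)$ are contractible. Therefore $E'/H$ is a classifying space for the free group $H/H'$, and up to homotopy $E/H$ is obtained from it by attaching one disc along each basis element $t_c$. This space is contractible.
\end{proof}

\section{Towers of stable curves}
\label{sec:towers}

In this section we introduce a class of varieties which dominates all others, and to which Lemma \ref{obstruction} can be applied.

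We first recall some toroidal geometry \cite{KKMS}. A pair $(X,U)$, with $X$ normal and $U \subset X$ open, is \emph{toroidal} if it is locally analytically isomorphic to a toric variety with its torus. For $x \in X$ and a small conical neighbourhood $B$ of $x$, the group $\Lambda_x = \pi_1(B \cap U)$ is a lattice. The classes of small punctured holomorphic discs, with centres in $B$, are the lattice points of a cone $\sigma_x \subset \Lambda_x \otimes \R$. The faces of $\sigma_x$ correspond to the strata near $x$. A meromorphic function $g$ on $B$ which is invertible on $B \cap U$ is a monomial times a unit. Its winding number is a linear form $\mathrm{ord}(g)$ on $\Lambda_x$, and $g$ is holomorphic at $x$ exactly when $\mathrm{ord}(g) \geq 0$ on $\sigma_x$.

\begin{lemma}
\label{extend}
Let $(X,U)$ be toroidal. If $g$ and $1-g$ are units on $U$, then $g$ extends to a morphism $X \to \P^1$.
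\end{lemma}
\begin{proof}
At lattice points of $\sigma_x$ where $\mathrm{ord}(g) \neq 0$, we have $\mathrm{ord}(1-g) = \min(0,\mathrm{ord}(g))$. As the left side is linear, $\mathrm{ord}(g)$ cannot take both signs on $\sigma_x$. So $g$ or $1/g$ is regular at $x$.
\end{proof}

Since cross-ratios embed $\Mbar_S$ in a product of projective lines \cite{GHP}, it follows that every morphism $U \to M_S$ extends to a morphism $X \to \Mbar_S$.

Let $F$ be an algebraically closed field of transcendence degree $d$ over $\C$. A \emph{configuration} is a finite subset of $\P^1(F)$ containing $0$, $1$ and $\infty$.

\begin{definition}
A \emph{tower} in $F$ is a sequence of pairs $(X_k,U_k)$, $0 \leq k \leq d$, with nested function fields $\C(X_k) \subset F$, where $X_0 = U_0$ is a point and $(X_k,U_k)$ is obtained from $(X_{k-1},U_{k-1})$ as follows. Take a configuration $S_k$ consisting of disjoint sections of $\P^1$ over $U_{k-1}$, and an element $z_k \in F$ transcendental over $\C(X_{k-1})$. Put $P_k = S_k \cup \{z_k\}$. Then $U_k$ is a connected finite \'etale cover of $U_{k-1} \times_{M_{S_k}} M_{P_k}$, and $X_k$ is the normalisation of $X_{k-1} \times_{\Mbar_{S_k}} \Mbar_{P_k}$ in $U_k$.
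\end{definition}

The map $\Mbar_{P_k} \to \Mbar_{S_k}$ is the universal curve, so the fibre product has local equation $ab = \text{monomial}$ at a node. Normalising in a finite cover replaces the lattices by sublattices of finite index and preserves the cones. Hence each $(X_k,U_k)$ is projective and toroidal, and the definition makes sense.

\begin{lemma}
\label{towersexist}
For any finite set $\Phi \subset F^\times$, there is a tower such that the elements of $\Phi$ are units on $U_d$.
\end{lemma}
\begin{proof}
We may assume $d > 0$. Choose an algebraically closed subfield $F' \subset F$ of transcendence degree $d-1$ over $\C$, and $z_d \in F \setminus F'$. Then $F'(z_d,\Phi)$ is the function field of a smooth projective curve over $F'$, mapping to $\P^1$ by $z_d$. Let $S_d \subset \P^1(F')$ be a configuration containing the branch points, and the images of the zeros and poles of the elements of $\Phi$. Over $\P^1 \setminus S_d$ we have a finite \'etale cover on which the elements of $\Phi$ are units. All this descends to a finitely generated subalgebra $R \subset F'$ over which the points of $S_d$ are disjoint sections. By induction there is a tower in $F'$ with a map $U_{d-1} \to \Spec(R)$. Pulling back along it gives $U_d$.
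\end{proof}

Fix a tower. We now describe its cones. A node of a stable pointed curve of genus $0$ is labelled by a partition of the marked points. Let $\calE_k$ be the disjoint union, over $j \leq k$, of the sets of partitions of $P_j$ into two parts of size at least two. A point $x \in X_k$ gives a stable $P_j$-pointed curve for each $j \leq k$, and so has a \emph{node set} contained in $\calE_k$. For $e$ in the node set, let $\ell_e$ be the linear form on $\Lambda_x$ given by the order of the smoothing parameter of that node. Put $\ell_e = 0$ for the other $e \in \calE_k$. Define $\ell_I$ in the same way for a partition $I$ of $S_{k+1}$.

If $x \in X_k$ lies over $b \in X_{k-1}$, the local equations above show that
\begin{equation}
\label{cone}
\sigma_x = \Big\{ (m',m'') \ : \ m' \in \sigma_b, \ \ \sum_{e|_{S_k} = I} m''_e = \ell_I(m') \text{ for each node $I$ of the $S_k$-curve at } b \Big\}.
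\end{equation}
Here $m''$ runs over nonnegative weights on the nodes of the $P_k$-curve at $x$. By induction, the forms $\ell_e$ identify $\sigma_x$ with \emph{the intersection of $\R_{\geq 0}^{\calE_k}$ and a rational linear subspace}. Consequently, two points of $\sigma_x$ lie in the interior of the same face if and only if they have the same support, and this support is the node set along the corresponding stratum.

The strata of $X_k$ are thus the connected components of the loci with a given node set. The cone, its lattice, and the forms $\ell_I$ are constant along a stratum $Z$; we write $\sigma_Z \subset \R^{\calE_k}$ and $\Lambda_Z$. If $Z \subset \overline{Z'}$, then $\sigma_{Z'}$ is a face of $\sigma_Z$, compatibly with the $\ell_I$. The description of faces also gives:

\begin{lemma}
\label{strata}
Distinct strata with the same node set $J$ have disjoint closures. If $Z$ is one of them, then near $\overline{Z}$ the smoothing parameters of the nodes in $J$ cut out $\overline{Z}$ as a set.
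\end{lemma}
\begin{proof}
A cone $\sigma_x$ has at most one face with support $J$. If it has one, then that face lies in every face whose support contains $J$.
\end{proof}

Next we pass to universal covers. For a toroidal pair $(X,U)$, let $\wh{X}$ be the completion of the universal cover $\widetilde{U}$ over $X$. A point $\wh{x}$ of it is a point $x \in X$ together with a component of the preimage of $B \cap U$ in $\widetilde{U}$, for $B$ small. These components define the topology. The group $\pi_1(U)$ acts with quotient $X$, and the stabiliser of $\wh{x}$ is the image of $\Lambda_x$. The construction is functorial for morphisms of pairs, and is unchanged by normalising in a finite cover of $U$. For $(\Mbar_P,M_P)$ it gives the augmented Teichm\"uller space $\wh{M}_P$ (see \cite{HK}). Each point of $\wh{M}_P$ \emph{pinches} a multicurve, and the points pinching exactly a given multicurve form a product of Teichm\"uller spaces.

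Write $\Gamma_k = \pi_1(U_k)$. Since $M_{P_k} \to M_{S_k}$ is a bundle of punctured spheres, $\Gamma_k$ is a subgroup of $\Gamma_{k-1} \times_{\Mod(S_k)} \Mod(P_k)$. Hence the monodromy map
\begin{equation}
\label{faithful}
\Gamma_k \longrightarrow \prod_{j \leq k} \Mod(P_j)
\end{equation}
is injective. At a point $\wh{x} \in \wh{X}_k$, it sends $m \in \Lambda_x$ to the multitwists about the pinched curves with exponents $\ell_e(m)$. In particular, $\Lambda_x$ injects into $\Gamma_k$. We also have
\begin{equation}
\label{fibreproduct}
\wh{X}_k = \wh{X}_{k-1} \times_{\wh{M}_{S_k}} \wh{M}_{P_k}.
\end{equation}
Indeed, this holds for the universal covers. It extends to the completions because the maps of local groups for $\Mbar_{P_k} \to \Mbar_{S_k}$ are surjective, and the local groups of the fibre product are the fibre products of the local groups.

Let $D$ be an effective Cartier divisor on $X_d$ which is disjoint from $U_d$. (For proper varieties we only need $D = 0$.) Let $\wh{X}^\circ \subset \wh{X}_d$ be the preimage of $X_d \setminus D$. Call $g \in \Gamma_d$ \emph{positive} if it is the image of an element of $\Lambda_x \cap \sigma_x$ at some $\wh{x} \in \wh{X}^\circ$. Conjugates of positive elements are positive.

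\begin{proposition}
\label{fixedsets}
If $g_1,\dots,g_r \in \Gamma_d$ are commuting positive elements, then their common fixed set in $\wh{X}^\circ$ is weakly contractible.
\end{proposition}
\begin{proof}
Given $\wh{x} \in \wh{X}_k$, a rational point of $\sigma_x$ can be viewed as a $k$-tuple of weighted multicurves, supported on the curves pinched by $\wh{x}$. We say that this tuple is \emph{admissible at $\wh{x}$}. For a tuple $m$, let $Z(m) \subset \wh{X}_k$ be the set of points pinching exactly the support of $m$. We first prove two statements by induction on $k$.
\begin{enumerate}
\item[(i)] A tuple which is admissible at some point is admissible at every point which pinches all the curves of its support.
\item[(ii)] If $m$ is a sum of admissible tuples whose supports do not cross, then $Z(m)$ is nonempty and contractible.
\end{enumerate}

Write $m = (m',m'')$, where $m''$ is the last entry. If $m'$ is admissible at $\wh{b}$, the numbers $\ell_I(m')$ define a weighted multicurve $\rho(m')$ on the $S_k$-punctured sphere. This does not depend on $\wh{b}$: by \eqref{faithful}, a multiple of $m'$ determines an element of $\Gamma_{k-1}$, whose image in $\Mod(S_k)$ is the multitwist about the same multiple of $\rho(m')$. By \eqref{cone}, the tuple $m$ is admissible at a point $\wh{x}$ over $\wh{b}$ exactly when three conditions hold: $m'$ is admissible at $\wh{b}$; the curves of $m''$ are pinched by $\wh{x}$; and forgetting $z_k$ turns $m''$ into $\rho(m')$. The last condition does not involve $\wh{x}$, which gives (i).

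For (ii), the space $Z(m')$ is nonempty and contractible by induction. At any $\wh{b} \in Z(m')$, all the summands of $m'$ are admissible by (i), and $m'$ is interior to $\sigma_b$. So the multicurve pinched by $\wh{b}$ on the $S_k$-punctured sphere is the support of $\rho(m')$. By linearity, $\rho(m')$ is obtained from $m''$ by forgetting $z_k$. Now \eqref{fibreproduct} shows that $Z(m) \to Z(m')$ is pulled back from the forgetful map between the corresponding strata of $\wh{M}_{P_k}$ and $\wh{M}_{S_k}$. That map is an isomorphism if $z_k$ lies on a pair of pants, and a disc bundle otherwise. This proves (ii).

Now let $m_i$ be the tuple attached to $g_i$. Commuting multitwists with positive exponents have non-crossing supports, by \cite[Proposition 3.4]{FM}. So (ii) applies to $m = \sum m_i$. Near a point at which $g_i$ is positive, the stratum whose face contains $m_i$ in its interior is fixed by $g_i$, lies in $\wh{X}^\circ$, and is part of $Z(m_i)$. Since $Z(m_i)$ is connected and is locally a single stratum, all of $Z(m_i)$ is fixed by $g_i$ and lies in $\wh{X}^\circ$. By (i), every point pinching the support of $m_i$ lies in the closure of $Z(m_i)$, so it is fixed by $g_i$. Conversely, a point fixed by $g_i$ pinches the support of $m_i$. Hence the common fixed set in $\wh{X}_d$ consists of the points pinching the support of $m$. By (i) again, it is the closure of $Z(m)$.

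At a point of $Z(m)$, the order of a local equation of $D$ is a nonnegative linear form on the cone. It vanishes on each $m_i$, hence at the interior point $m$, hence identically. So $Z(m) \subset \wh{X}^\circ$.

Finally, near a point $\wh{x}$ of the closure, $Z(m)$ lies over a single orbit of a toric chart. A basic neighbourhood of $\wh{x}$ meets $Z(m)$ in the universal cover of a space homotopy equivalent to a torus, which is contractible. It meets the closure in a set which a real one-parameter subgroup contracts to the stratum of $\wh{x}$, and hence to $\wh{x}$. By \cite[Theorem 6]{McCord}, the inclusion of $Z(m)$ in its closure in $\wh{X}^\circ$ is a weak equivalence.
\end{proof}

\section{Folding the dual trees}
\label{sec:folding}

Our aim here is to construct the rational functions promised in the introduction. Fix a tower in $F$. Let $V$ be the set of valuations $v:F^\times \to \R$ which are trivial on $\C$, and let $Z_k(v)$ be the stratum of $X_k$ containing the centre of $v$.

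For a configuration $P$, let $\tau_v(P)$ be the tree spanned by $P$ in the Berkovich line over $(F,v)$, with the points of $P$ removed. Its points $\eta$ are valuations on the rational function field $F(u)$ extending $v$. Its \emph{vertices} are its branch points. Each of its \emph{edges} is labelled by the partition of $P$ that it induces. The unbounded edges go to the points of $P$. The bounded ones correspond to the nodes of the stable reduction, their lengths being the valuations of the smoothing parameters. For $g \in F(u)^\times$, the function $\eta \mapsto \eta(g)$ is continuous and piecewise linear on the tree, with integer slopes bounded by $\deg(g)$.

For a partition $e \in \calE_k$ of $P_j$, let $\ell_e(v)$ be the length of the edge $e$ of $\tau_v(P_j)$, or $0$ if there is no such edge. This edge is contained in $\tau_v(S_j)$. An integral linear relation among the forms $\ell_e$ and $\ell_I$ on a stratum says that a monomial in the smoothing parameters is a unit there. Hence the vector $(\ell_e(v))_{e \in \calE_k}$ lies in $\sigma_{Z_k(v)}$, and the value of $\ell_I$ on it is the length of the edge $I$ of $\tau_v(S_{k+1})$. The following proposition slices this vector into pieces which stay in the cone.

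\begin{proposition}
\label{folding}
There are $\psi_1,\dots,\psi_d \in F(u)^\times$ with the following properties for every $v \in V$.
\begin{enumerate}
\item The function $\eta \mapsto \eta(\psi_j)$ is not constant on any segment of $\tau_v(S_j)$.
\item For a partition $e \in \calE_d$ of $P_j$, put
\[ m_e(v,y) = \sum_{\eta \in e, \ \eta(\psi_j) = y} \frac{1}{|s(\eta)|}, \]
where $\eta$ runs over the edge $e$ of $\tau_v(P_j)$, and $s(\eta)$ is the slope at $\eta$ of the function in (1). Then, for all but finitely many $y \in \R$, the vector $m(v,y)$ lies in $\sigma_{Z_d(v)}$.
\end{enumerate}
\end{proposition}

\subsection{Rational functions with prescribed valuations}
We first show that valuations of rational functions can be glued along the edges of a tree, uniformly in $v$.

\begin{lemma}
\label{realise}
Let $S \subset P$ be configurations. Let $h$ be a function of $(v,\eta)$ built from finitely many functions $\eta(g)$, $g \in F(u)^\times$, by maxima, minima and $\Q$-linear combinations. Suppose that for each partition $C$ of $P$ there is $g_C \in F(u)^\times \otimes \Q$ such that $h = \eta(g_C)$ on the edge $C$ of $\tau_v(P)$, for all $v$ for which this edge exists and lies in $\tau_v(S)$. Then there are an integer $K \geq 1$ and $\psi \in F(u)^\times$ with $\eta(\psi) = Kh$ on $\tau_v(S)$ for all $v$.
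\end{lemma}
\begin{proof}
We construct a kind of partition of unity. Identify a partition $C$ with its part not containing $\infty$. Choose numbers $\lambda_p \in \C$, for $p \in P \setminus \{\infty\}$, which are linearly independent over $\Q$. Let $\lambda_C$ be the average of the $\lambda_p$ with $p \in C$. The $\lambda_C$ are distinct and nonzero. Put
\[ \beta = \Big( \sum_p \frac{\lambda_p}{u-p} \Big) \Big/ \Big( \sum_p \frac{1}{u-p} \Big), \qquad q_C = \prod_{C' \neq C} (\beta - \lambda_{C'}). \]
Let $\eta$ be an interior point of the edge $C$ of $\tau_v(P)$, at distance $r > 0$ from the nearest vertex, and pick $p_0 \in C$. Up to an error of valuation at least $r$, the function $(u-p_0)/(u-p)$ equals $1$ if $p \in C$, and $0$ otherwise. So $\eta(\beta - \lambda_C) \geq r$, and therefore
\begin{equation}
\label{unity}
\eta(q_C) = 0, \qquad \eta(q_{C'}) \geq r \quad \text{for } C' \neq C.
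\end{equation}

At a vertex $\eta_0$, we have $\eta_0(\beta) = 0$ by continuity. The residue field of $\eta_0$ is a rational function field over that of $v$. The residue of $\beta$ in it is not constant, as $\beta$ is close to different constants on different adjacent edges. It follows that, for given $a_0,\dots,a_n \in F(u)^\times$ and all large $M$, we have
\begin{equation}
\label{vertexmin}
\eta_0 \Big( \sum_i a_i \beta^{iM} \Big) = \min_i \eta_0(a_i)
\end{equation}
for every $v$ and every vertex $\eta_0$ of $\tau_v(P)$. Indeed, divide by an $a_i$ of least valuation and take residues. The nonzero residues of the coefficients have degrees bounded independently of $v$ and $\eta_0$. So the nonzero terms have distinct orders at a zero of the residue of $\beta$, and cannot cancel.

Put $\Delta_C = |h - \eta(g_C)|$. After multiplying $h$ by a positive integer $K$, we may assume that each $g_C$ lies in $F(u)^\times$, and that each $\Delta_C$ has the form $\min_i \eta(a_i) - \min_j \eta(b_j)$. By \eqref{vertexmin}, there is $w_C \in F(u)^\times$ whose valuation equals $\Delta_C$ at all vertices, for all $v$. Let $B$ bound the degrees of all the $g_C$ and $w_C$, choose $M > 4B$, and set
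\[ \psi = \frac{\sum_C g_C w_C q_C^M}{\sum_C w_C q_C^M}. \]

Let $\eta$ be an interior point of an edge $C$ which lies in $\tau_v(S)$, at distance $r$ from the nearest vertex $\eta_0$. At $\eta_0$ we have $\Delta_C = 0$ and $\Delta_{C'} = |\eta_0(g_{C'}/g_C)|$. By \eqref{unity} and the bound on slopes, for $C' \neq C$ we get
\[ \eta(w_C q_C^M) \leq Br, \qquad \eta(w_{C'} q_{C'}^M) \geq \Delta_{C'}(\eta_0) + (M-B)r, \qquad \eta(g_{C'}/g_C) \geq -\Delta_{C'}(\eta_0) - 2Br. \]
So the term indexed by $C$ has strictly the least valuation in both sums. Hence $\eta(\psi) = \eta(g_C) = h$. The equality extends to the vertices by continuity.
\end{proof}

\subsection{Tame functions}
To apply Lemma \ref{realise}, we need functions given by a single formula on each edge. We set up a class of functions with this property.

A \emph{monomial} on $V \times \R$ is a function $v(g) + ky$, with $g \in F^\times$ and $k \in \Q$; we call $k$ its \emph{slope}. As $F$ is algebraically closed, monomials form a $\Q$-vector space. A function is \emph{PL} if it is built from monomials by finitely many maxima and minima. We use the same word for functions on $V$ and on $V \times [0,\infty)$. For $g_1,\dots,g_n \in F^\times$, the set of vectors $(v(g_1),\dots,v(g_n))$ is a finite union of closed rational polyhedral cones \cite{BG}. So any function which depends continuously and piecewise $\Q$-linearly on such a vector and on $y$ is PL: it extends to $\R^{n+1}$, where it is a difference of two minima of linear forms.

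A finite set $W \subset F^\times$ containing $1$ defines \emph{walls} $y = v(w)$, for $w \in W$. A \emph{chamber} is a set of pairs $(v,y)$ defined by prescribing a strict sign for each $y - v(w)$. A function on $V \times \R$ or $V \times [0,\infty)$ is \emph{tame} if it is PL and, for some $W$, it agrees with a monomial on each chamber in its domain. The point of this definition is to exclude functions such as $\min(v(g),0)$, which bend along a locus not involving $y$. We will use three simple facts.
\begin{enumerate}
\item[(T1)] If $c$ is a PL function on $V$, then for suitable $W$ the sets $\{y < c(v)\}$ and $\{y > c(v)\}$ are unions of chambers, away from the walls. It suffices that $W$ contain the functions occurring in $c$.
\item[(T2)] Linear combinations of tame functions are tame. The maximum and minimum of two tame functions are tame if, on each chamber, the two functions either agree or have different slopes. Indeed, monomials of different slopes agree precisely along a wall.
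\item[(T3)] Given a PL function $a$ on $V$ and $\epsilon > 0$, there is a tame function $\xi$ on $V \times [0,\infty)$ with $\xi(v,0) = a(v)$ and all slopes in $(0,\epsilon)$. To see this, write $a = \min_i v(g_i) - \min_j v(g'_j)$, and take
\[ \xi = \min_i \big(v(g_i) + k_i y\big) - \min_j \big(v(g'_j) + k'_j y\big) \]
with distinct rational $k_i \in (\epsilon/2,\epsilon)$ and distinct rational $k'_j \in (0,\epsilon/2)$.
\end{enumerate}

Call a tame function $L \geq 0$ on $V \times [0,\infty)$ a \emph{profile} if it is non-increasing in $y$, and strictly decreasing wherever it is positive. On each chamber, a profile is either identically zero, or everywhere positive with negative slope. In particular, its nonzero slopes are bounded away from $0$.

\subsection{The construction}

\begin{proof}[Proof of Proposition \ref{folding}]
By induction on $k$, we construct $\psi_k$ satisfying (1), an integer $K_k \geq 1$, and profiles $L_e$ for $e \in \calE_k$, such that for all $v$ and all $y \geq 0$:
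\begin{enumerate}
\item[(a)] if $e$ is a partition of $P_j$, then $L_e(v,y)$ is the length of the part of the edge $e$ on which $\eta(\psi_j) \geq K_j y$, and $L_e(v,0) = \ell_e(v)$;
\item[(b)] the vector $(L_e(v,y))_{e \in \calE_k}$ lies in $\sigma_{Z_k(v)}$.
\end{enumerate}
This suffices. After replacing the $\psi_j$ by powers, we may assume that all the $K_j$ equal some $K$. Then $m(v,y) = 0$ for $y < 0$, while $m_e(v,y) = -\frac{d}{dy} L_e(v,y/K)$ for all but finitely many $y > 0$. By (b), this vector lies in the linear span of $\sigma_{Z_d(v)}$. Its entries are nonnegative, so it lies in the cone.

Suppose the construction has been made up to $k-1$. Write $L'(v,y) = (L_e(v,y))_{e \in \calE_{k-1}}$. For a partition $I$ of $S_k$ with both parts of size at least two, condition (b) dictates the definition
\[ L_I(v,y) = \ell_I\big(L'(v,y)\big), \]
where $\ell_I$ is the linear form on $\sigma_{Z_{k-1}(v)}$. Note that $L_I(v,0)$ is the length of the edge $I$ of $\tau_v(S_k)$.

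\begin{claim}
The function $L_I$ is a profile.
\end{claim}
\begin{proof}
For a stratum $Z \neq U_{k-1}$ of $X_{k-1}$, let $c_Z(v)$ be the least value of $v$ on the ideal of $\overline{Z}$ at the centre of $v$. This is PL, since a twist of the ideal sheaf is globally generated. It is positive exactly when the centre lies in $\overline{Z}$.

For any stratum $Z$, the set of $v$ with $Z \subset \overline{Z_{k-1}(v)}$ is defined by the closed conditions $c_{Z'}(v) = 0$, for all $Z'$ with $Z \not\subset \overline{Z'}$. On this set $\sigma_{Z_{k-1}(v)}$ is a face of $\sigma_Z$, so $L_I$ is a fixed linear combination of the $L_e$. These finitely many closed sets cover $V$. Hence $L_I$ is PL.

Next we prove tameness. Choose walls which work for all $L_e$ with $e \in \calE_{k-1}$, and fix a chamber. On it, the support $J$ of $L'(v,y)$ is constant. If $J$ is empty then $L_I = 0$, so assume not. The vector $L'(v,y)$ is interior to a face of $\sigma_{Z_{k-1}(v)}$. This face is $\sigma_Z$ for a stratum $Z = Z(v,y)$ with node set $J$, whose closure contains the centre of $v$. Where $Z(v,y)$ is constant, $L_I$ is a fixed linear combination of the $L_e$, and so is a monomial.

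It remains to separate the possible strata by walls. If $Z(v,y) = Z$, then
\[ y < B_1 \min_{e \in J} \ell_e(v) \leq B_2\, c_Z(v) \]
for integers $B_1,B_2$ independent of $(v,y)$. The first inequality holds because the profiles $L_e$, $e \in J$, are still positive at $y$. The second follows from Lemma \ref{strata} and the Nullstellensatz. Conversely, suppose $Z$ has node set $J$ and $y < B_2\, c_Z(v)$. Then the centre of $v$ lies in $\overline{Z}$, so $Z(v,y) = Z$ by Lemma \ref{strata}. By (T1), we can therefore add walls so that $Z(v,y)$ is constant on each chamber. Thus $L_I$ is tame.

Finally, inside a chamber the vector $-\partial L'/\partial y$ is nonnegative, lies in the span of the cone, and has the same support as $L'$. The two vectors are therefore interior to the same face. As $\ell_I \geq 0$ on the cone, it is positive on one exactly when it is positive on the other. So $L_I$ has negative slope where it is positive, and slope zero elsewhere.
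\end{proof}

We now fold each edge of $\tau_v(S_k)$. Let $I = I_0 \sqcup I_1$ be any partition of $S_k$ into nonempty parts, with $|I_0| \geq 2$. Choose a coordinate $\zeta_I \in F(u)$ on $\P^1$ with its pole at a point $s_0 \in I_0$ and its zero in $I_1$. Put
\[ a(v) = \max_{s \in I_0 \setminus \{s_0\}} v(\zeta_I(s)). \]
When the edge $I$ exists, $x = \eta(\zeta_I)$ identifies it isometrically with $[a(v), a(v) + L_I(v,0)]$, or with $[a(v),\infty)$ if $|I_1| = 1$. At other points of $\tau_v(S_k)$, the value of $x$ lies outside the interior of this interval. Choose $\epsilon > 0$ such that all nonzero slopes of $L_I$ are less than $-\epsilon$; if $|I_1| = 1$, take $\epsilon = 1$. Let $\xi$ be given by (T3). We define a function $h_I(v,x)$ on $V \times \R$ as follows.

If $|I_1| = 1$, let $h_I(v,\cdot)$ be the inverse of the increasing function $\xi(v,\cdot)$ on $[a(v),\infty)$, and zero elsewhere.

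If $|I_1| \geq 2$, let $c(v)$ be the first zero of $L_I(v,\cdot)$. On $[0,c(v)]$, the function $\xi$ increases strictly from $a(v)$, the function $\xi + L_I$ decreases strictly from $a(v) + L_I(v,0)$, and the two meet at $y = c(v)$. Define $h_I$ by
\[ h_I\big(v,\xi(v,y)\big) = h_I\big(v,\xi(v,y) + L_I(v,y)\big) = y \qquad (0 \leq y \leq c(v)), \]
and by $h_I = 0$ outside $[a(v),a(v) + L_I(v,0)]$. Thus $h_I$ rises from $0$ to $c(v)$ along the edge and then falls back to $0$. If the edge does not exist, then $h_I(v,\cdot) = 0$.

In both cases $h_I$ is PL, since we have inverted PL functions with slopes bounded away from $0$. It is also tame. Indeed, a chamber for $\xi$ and $L_I$ has the form $c_1(v) < y < c_2(v)$, where $c_1$ is PL and $c_2$ is PL or infinite. Its image under either of the functions being inverted has the same form, and there $h_I$ is the inverse of a monomial, which is again a monomial. Now apply (T1).

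Put $h(v,\eta) = \sum_I h_I(v,\eta(\zeta_I))$. On the edge $I$ of $\tau_v(S_k)$, only the term indexed by $I$ can be nonzero. Let $W_I$ define walls for $h_I$, and let $P$ be a configuration containing $S_k$ and all the sets $\zeta_I^{-1}(W_I)$. Consider an edge $C$ of $\tau_v(P)$ which lies in $\tau_v(S_k)$. It lies in the edge $I = C|_{S_k}$. For $w \in W_I$, the sign of $\eta(\zeta_I) - v(w)$ on its interior is determined by the side of $C$ on which $\zeta_I^{-1}(w)$ lies. So on this edge $h$ is given by a monomial which depends only on $C$. Lemma \ref{realise} now provides $\psi_k$ and $K_k$ with $\eta(\psi_k) = K_k h$ on all the trees $\tau_v(S_k)$. Property (1) holds by construction.

It remains to check (a) and (b). With $I$ and $\xi$ as above, let $p(v) = v(\zeta_I(z_k))$. The point $z_k$ cuts the edge $I$ into the parts $x \leq p(v)$ and $x \geq p(v)$, either of which may be empty. These are the edges of $\tau_v(P_k)$ labelled
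\[ e^- = I_0 \sqcup (I_1 \cup \{z_k\}), \qquad e^+ = (I_0 \cup \{z_k\}) \sqcup I_1. \]
Every element of $\calE_k \setminus \calE_{k-1}$ arises in this way. If $|I_1| = 1$, only $e^-$ is bounded, and the length in (a) is $L_{e^-} = \max(0,p - \xi)$. Otherwise the lengths are
\[ L_{e^-} = \max\big(0,\min(L_I, p - \xi)\big), \qquad L_{e^+} = L_I - L_{e^-}. \]
The slopes of $p - \xi$ lie in $(-\epsilon,0)$, so they differ from $0$ and from all slopes of $L_I$. Hence these functions are tame by (T2). Where positive, each equals one of the strictly decreasing functions $L_I$, $p - \xi$ and $\xi + L_I - p$. So they are profiles, and (a) holds. They vanish if the corresponding node is absent, and $L_{e^-} + L_{e^+} = \ell_I(L')$. By \eqref{cone}, this gives (b).
\end{proof}

\begin{remark}
The function $a(v)$ is usually not the valuation of an element of $F$. The failure reflects the cotangent line to a branch of the node, which can be a nontrivial line bundle. This is why we fold the edges. On the way up, the varying slopes in (T3) absorb the line bundle. On the way down they cancel, leaving the prescribed profile.
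\end{remark}

\section{The main theorem}
\label{sec:proof}

We now combine the three preceding sections. The link between them is the lifting of Dehn twists along branched covers of spheres, familiar from Thurston's theory of rational maps \cite{DH}.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Reduction to a tower.} By Chow's lemma, we may assume that $X$ is open in a projective variety $\overline{X}$. After blowing up, $\overline{X} \setminus X$ is the support of an effective Cartier divisor. Embed $\overline{X}$ in projective space by linearly independent sections $x_0,\dots,x_n$, with $x_0$ vanishing on $\overline{X} \setminus X$. Let $F$ be an algebraic closure of $\C(X)$. By Lemma \ref{towersexist}, there is a tower in $F$ such that $x_i/x_j$ and $1 - x_i/x_j$ are units on $U_d$ for all $i \neq j$. By Lemma \ref{extend}, the $x_i$ are locally totally ordered by divisibility on $X_d$. So we get an alteration $X_d \to \overline{X}$. The preimage of $X$ is $X_d \setminus D$, for an effective Cartier divisor $D$ disjoint from $U_d$. Write $\Gamma = \Gamma_d$, viewed as a subgroup of $\prod_j \Mod(P_j)$ by \eqref{faithful}.

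\emph{Construction of $Y$.} Take $\psi_1,\dots,\psi_d$ from Proposition \ref{folding}. Let $T$ be a configuration with at least five elements which contains $\psi_j(P_j)$ and the critical values of $\psi_j$, for all $j$. Put $Q_j = \psi_j^{-1}(T) \supset P_j$. The vectors $m(v,y)$ have bounded denominators, and $X_d$ has finitely many strata. So we may choose $N$, divisible by $N_0$ and by each $(\deg \psi_j)!$, such that
\begin{equation}
\label{integral}
N \cdot m(v,y) \in \Lambda_{Z_d(v)} \cap \sigma_{Z_d(v)}
\end{equation}
for every $v$ and all but finitely many $y$.

Choose a finite extension of $\C(X_d)$ in $F$ over which $T$, the $Q_j$ and the $\psi_j$ are defined, and which contains $N$-th roots of all cross-ratios of $T$. By resolution of singularities, it has a smooth projective model $\overline{Y}$, mapping to $X_d$ and $\Mbar_T$, with an open subset $U$ such that:
\begin{itemize}
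\item $\overline{Y} \setminus U$ is a simple normal crossings divisor, and $U$ maps to $U_d$;
\item over $U$, the sets $T$ and $Q_j$ consist of disjoint sections, and each $\psi_j$ is a family of branched covers $(\P^1,Q_j) \to (\P^1,T)$, unramified outside $T$.
\end{itemize}
Let $Y \subset \overline{Y}$ be the preimage of $X$. It contains $U$, and $f:Y \to X$ is an alteration.

Fix a base point in $U$, and let $\rho:\pi_1(U) \to \Mod(T)$ be the monodromy. A \emph{meridian} is a loop which follows some path to a small disc transverse to a component of $Y \setminus U$, goes round its boundary, and returns. If $v \in V$ extends the valuation of that component, then $\rho$ sends the meridian to a multitwist. Its curves, which we call \emph{vanishing cycles}, correspond to the bounded edges of $\tau_v(T)$. Its exponents are the lengths of these edges. They are valuations of cross-ratios, so they are divisible by $N$.

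\emph{Lifting twists.} Consider the covers $\psi_j$ at the base point. Let $\Mod^\psi \subset \Mod(T)$ be the subgroup of classes which lift along every $\psi_j$ to a homeomorphism fixing $Q_j$ pointwise. Such a lift is unique, since a deck transformation fixing three points is trivial. Lifting and then forgetting $Q_j \setminus P_j$ gives a homomorphism
\[ \theta:\Mod^\psi \longrightarrow \prod_j \Mod(P_j). \]
As the covers exist over all of $U$, the image of $\rho$ lies in $\Mod^\psi$, and $\theta \circ \rho$ is the natural map $\pi_1(U) \to \Gamma$. Every $t_c = \delta_c^N$ also lies in $\Mod^\psi$. Its lift along $\psi_j$ is
\begin{equation}
\label{lift}
\prod_{c' \subset \psi_j^{-1}(c)} \delta_{c'}^{\,N/\deg(c' \to c)}.
\end{equation}

\begin{claim}
\label{positive}
If $c$ is a vanishing cycle, then $\theta(t_c)$ is a positive element of $\Gamma$.
\end{claim}
\begin{proof}
Let $c$ come from a meridian with valuation $v$. The path and the disc determine a point $\wh{x} \in \wh{X}^\circ$, which lies over $Z_d(v)$ if the disc is general. Over the disc, $\psi_j$ degenerates to an admissible cover \cite[\S 4]{HM}. Thus each edge $e'$ of $\tau_v(Q_j)$ maps onto an edge of $\tau_v(T)$, multiplying lengths by an integer $n(e')$. The components of $\psi_j^{-1}(c)$ are the vanishing cycles of the edges $e'$ over the edge of $c$, and they have degrees $n(e')$. On forgetting $Q_j \setminus P_j$, the curve of $e'$ becomes the curve of a bounded edge $e$ of $\tau_v(P_j)$ if $e' \subset e$. If $e'$ lies in no such edge, the curve becomes trivial or peripheral. By \eqref{lift}, $\theta(t_c)$ is therefore the tuple of multitwists about the curves pinched by $\wh{x}$ in which $e$ has exponent
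\[ N \sum_{e' \subset e} \frac{1}{n(e')}, \]
where $e'$ runs over edges above the edge of $c$.

The tree $\tau_v(T)$ contains the line joining $0$ to $\infty$, and $\eta(\psi_j)$ is the position of the retraction of $\psi_j(\eta)$ to this line. By Proposition \ref{folding}(1), $\psi_j$ maps all of $\tau_v(S_j)$ into the line. So if the edge of $c$ is not on the line, all the exponents vanish and $\theta(t_c) = 1$. If it is on the line, choose a general point $y$ in it. The points $\eta \in e$ with $\eta(\psi_j) = y$ correspond bijectively to the edges $e'$ in the sum, and $|s(\eta)| = n(e')$. The vector of exponents is then $N \cdot m(v,y)$. By \eqref{integral}, $\theta(t_c)$ is a positive element of $\Gamma$ fixing $\wh{x}$.
\end{proof}

\emph{The factorisation.} Let $G \subset \Mod^\psi$ be generated by the image of $\rho$ and the $t_c$ for all vanishing cycles $c$. Let $\calS$ be the union of the $G$-orbits of the vanishing cycles. Then $G$ preserves $\calS$ and contains $H(\calS)$. By Claim \ref{positive}, $\theta$ maps $G$ to $\Gamma$. By conjugation, $\theta(t_c)$ is then positive for every $c \in \calS$. Let $E$ be an $\calS$-model for $G$. Each $\theta(A_\mu)$ is generated by commuting positive elements. So Proposition \ref{fixedsets} and Lemma \ref{obstruction} give a $\theta$-equivariant map $E \to \wh{X}^\circ$.

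Let $\wh{Y}$ be the completion attached to $(Y,U)$. Lift a triangulation of $Y$ compatible with the strata, and give $\wh{Y}$ the resulting structure of a $\pi_1(U)$-CW complex. The isotropy group of a point is generated by commuting meridians, one for each component of $Y \setminus U$ through its image. Their vanishing cycles form a multicurve $\mu \subset \calS$, and $\rho$ maps the isotropy group into $A_\mu$. So Lemma \ref{obstruction} gives a $\rho$-equivariant map $\wh{Y} \to E$.

We now have two equivariant maps $\wh{Y} \to \wh{X}^\circ$: the composite through $E$, and the map induced by the morphism $Y \to X_d \setminus D$. Meridians map to positive elements of $\Gamma$, since they bound holomorphic discs. By Proposition \ref{fixedsets} and Lemma \ref{obstruction}, the two maps are equivariantly homotopic. Passing to quotients, $f$ is homotopic to the composite
\[ Y \longrightarrow E/G \longrightarrow X_d \setminus D \longrightarrow X. \]
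The space $E/G$ is aspherical by Proposition \ref{aspherical}. Hence the first map factors up to homotopy through $B\pi_1(Y)$.
\end{proof}

\begin{remark}
Theorem \ref{main} can be restated in terms of pro-objects. Fix an algebraic closure of $\C(X)$, and let $Y$ run over the alterations of $X$ with function field inside it. Applying the theorem to each $Y$ shows that $\{Y\} \to \{B\pi_1(Y)\}$ is an isomorphism of pro-objects in the homotopy category. No profinite completion is involved.
\end{remark}

\section{An application: the cohomology of projective groups}
\label{sec:application}

A \emph{projective group} is the fundamental group of a smooth projective variety. We close by deducing that such groups account for the rational cohomology of all smooth projective varieties.

\begin{proof}[Proof of Corollary \ref{maincor}]
Let $g:B\pi_1(Y) \to X$ be the map in Theorem \ref{main}. Then $f^*$ factors through $H^*(B\pi_1(Y),g^*A)$, which proves (1). If $X$ is smooth and projective, then $Y$ is proper and quasi-projective, hence projective. On rational cohomology we have $f_* f^* = \deg(f)$. So $f^*$ is injective, and therefore so is the ring homomorphism $g^*$.
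\end{proof}

In particular, every Hodge structure occurring in the cohomology of a projective manifold also occurs, in the same degree, inside the image of $H^*(\pi_1(Y),\Q) \to H^*(Y,\Q)$ for a projective manifold $Y$ of the same dimension. This has the following consequence.

\begin{corollary}
Fix integers $d$ and $p$. Suppose that on every smooth projective variety $Y$ of dimension $d$, the Hodge classes in the image of $H^{2p}(\pi_1(Y),\Q) \to H^{2p}(Y,\Q)$ are algebraic. Then the Hodge conjecture holds in codimension $p$ for all smooth projective varieties of dimension $d$.
\end{corollary}
\begin{proof}
If $\alpha$ is a Hodge class on $X$, then $f^*\alpha$ is a Hodge class coming from $\pi_1(Y)$, so it is algebraic. Hence so is $\alpha = f_* f^* \alpha / \deg(f)$.
\end{proof}

The proof of Theorem \ref{main} relies on a large supply of rational functions, and the result does not extend to K\"ahler manifolds.

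\begin{example}
Let $X$ be a complex K3 surface containing no curves. Let $f:Y \to X$ be a surjective holomorphic map from a connected smooth compact complex surface. By purity of the branch locus, the finite part of the Stein factorisation of $f$ is unramified. It is therefore trivial, as $X$ is simply connected. So $f$ is bimeromorphic, $Y$ is simply connected, and $B\pi_1(Y)$ is contractible. But $f$ has degree one, so it is not null-homotopic.
\end{example}

\end{document}
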